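\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}\newcommand{\sG}{\mathsf G}\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\tr}{tr}

\title{Existence of embedded minimal submanifolds in closed Riemannian manifolds}
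\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed Riemannian $n$-manifold contains infinitely many closed, smooth, embedded minimal submanifolds of each dimension $k$ with $3\le k<n/2$. Nothing is assumed about the metric or the topology, and the submanifolds can be chosen to equidistribute. They are obtained by joining a large random collection of small spheres with thin necks. The necks are chosen so that the forces they exert cancel the mean curvature of the spheres, and also bend the spheres away from one another.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statements}
Let $(M,g)$ be a closed, connected, smooth Riemannian $n$-manifold, and $G_k(M)$ its bundle of unoriented $k$-planes. We call a $k$-varifold \emph{smooth} if it has a smooth non-negative density with respect to the natural volume of $G_k(M)$. A constant density gives a stationary varifold, by the divergence theorem.

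\begin{thm}\label{thm:main}
Suppose $k\ge3$ and $n\ge 2k+1$, and let $V_0$ be a smooth stationary $k$-varifold in $M$ of mass one. Then there are closed, smooth, embedded, possibly disconnected minimal $k$-submanifolds $\Sigma_i\subset M$ such that $|\Sigma_i|/\operatorname{Vol}(\Sigma_i)\to V_0$ as varifolds.
\end{thm}

Taking $V_0$ of constant density and passing to connected components, we get the following.

\begin{coro}\label{coro:main}
If $3\le k<n/2$, every closed Riemannian $n$-manifold contains infinitely many closed, connected, smooth, embedded minimal $k$-submanifolds. Their tangent planes are dense in $G_k(M)$.
\end{coro}

\begin{rmk}
Cheng and Zhou \cite{CZ} found one branched immersed minimal surface in every closed $4$ or $5$-manifold. Corollary~\ref{coro:main} carries the existence of classical solutions over to submanifolds of every higher dimension. It also gives infinitely many, with neither branch points nor self-intersections, throughout the range $n\ge2k+1$ in which a generic map is an embedding. It does not contain the theorem of \cite{CZ}, because our proof does not cover $k=2$. We use that a small ball in $\RR^k$ has polynomially small capacity.
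\end{rmk}

The proof goes as follows.
\begin{itemize}
\item We realize a stationary varifold near $V_0$ as the average of a smooth family of embedded $k$-spheres, and sample about $\ep^{k+1-n}$ of them. Where two spheres pass at distance about $\ep$, they may be joined by a minimal neck, which pulls them together like a spring.
\item Many pairs of spheres pass much closer than $\ep$. We separate them by small bumps with independent random signs. We then select necks at random, with probabilities tuned so that the expected force cancels the mean curvature of the bumpy spheres. The fluctuations displace the spheres by much less than the separation gained.
\item The glued submanifold is corrected by a diffeomorphism of $M$ and a normal graph. The diffeomorphism cannot create intersections. The graph is too small to do so, thanks to a nearly sharp sup-norm estimate, which rests on a Poincar\'e inequality and on expansion properties of the network of necks.
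\end{itemize}

\subsection{Context}
Almgren \cite{Alm} produced a stationary integral varifold of each dimension in any closed Riemannian manifold. Whether there is always a closed minimal submanifold is a basic question; see \cite[Section 1.5]{Mar}. For hypersurfaces with $3\le n\le7$, Pitts \cite{Pit} and Schoen--Simon \cite{SS} obtained a smooth embedded one, Song \cite{Song} obtained infinitely many, and Marques--Neves--Song \cite{MNS} proved equidistribution for generic metrics.

For surfaces in higher codimension, harmonic maps are available. Sacks and Uhlenbeck \cite{SU} treated manifolds that are not aspherical. Cheng and Zhou \cite{CZ} removed the topological hypothesis for $n=4,5$ by means of multisections, which are now known to exist in all dimensions \cite{CMRZ}. Nguyen \cite{Ngu} found two branched minimal surfaces for every metric and every $n\ge4$, and infinitely many embedded ones for generic metrics when $n\ge5$. By a theorem of White \cite{Whi}, for a generic metric all simple closed minimal immersions with $2k<n$ are embeddings. To our knowledge, for $k\ge3$ and codimension at least two, the existence of even one smooth closed embedded minimal submanifold for an arbitrary metric was not known.

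Our method belongs to the tradition of gluing with catenoidal necks; see Kapouleas \cite{Kap}, Fakhi--Pacard \cite{FP}, and, in higher codimension, Arezzo--Pacard \cite{AP}. The treatment of Killing fields by a conservation law is standard there. The screening effect of many small necks is that of Cioranescu--Murat \cite{CM}. The use of local perturbations and a quantitative Sard lemma follows Yomdin \cite{YC} and Donaldson \cite{Don}.

\subsection{Notation}
The constants $c,C>0$ do not depend on the neck size $\ep$. We write $a\lesssim a'$ if $a\le C|\log\ep|^Ca'$. The mean curvature vector is $H$, and $\cJ=-\Delta^\perp+\cdots$ is the second variation operator on normal fields. By $\Gamma(y)=c_k|y|^{2-k}$ we mean the fundamental solution of $-\Delta$ on $\RR^k$. We fix $p>k$. For a vector field $X$ we put $\phi_X(x)=\exp_xX(x)$. Vectors and planes at nearby points are compared by parallel transport.

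An event is \emph{overwhelming} if it fails with probability $O(\ep^C)$ for every $C$. We may thus intersect polynomially many such events, for instance over a fine net. Besides the inequalities of Hoeffding and Bernstein, we use three facts.
\begin{enumerate}
\item[(P1)] (Matrix Bernstein inequality \cite{Tro}.) Let $X_j$ be independent non-negative symmetric matrices of size at most $\ep^{-C}$, with $\|X_j\|\le\eta\le1$ and $\|\mathbb E\sum X_j\|\le C$. Then $\|\sum(X_j-\mathbb EX_j)\|\lesssim\eta^{1/2}$ is overwhelming.
\item[(P2)] Let $t_1,\dots,t_N$ be independent with law $m$, and let $\varphi\ge0$. Suppose that $\varphi$, $N\int\varphi(t,\cdot)dm$, $N\int\varphi(\cdot,t)dm$ and $N^2\iint\varphi$ are all bounded by $B$. Then $\Xi=\sum_{j\ne l}\varphi(t_j,t_l)\lesssim B$ is overwhelming. Indeed, the expectation of $\Xi$ given any $2q$ of the variables is at most $Cq^2B$, so $\mathbb E\,\Xi^q\le(Cq^2B)^q$, and we take $q\approx|\log\ep|^2$. This is the moment argument of \cite{JOR}.
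\item[(P3)] (Local lemma \cite{EL}.) Consider finitely many events determined by independent variables. If each has probability at most $\eta<1$ and shares variables with at most $1/(4\eta)$ others, then all of them can be avoided.
\end{enumerate}

\subsection{Organization}
Section~\ref{sec:setup} constructs the necks and the family of spheres. In Section~\ref{sec:choice} we choose the spheres, the bumps and the necks. Sections~\ref{sec:model} and~\ref{sec:glue} contain the linear analysis, first for a network of springs and then on the glued submanifold. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Setting up the gluing problem}\label{sec:setup}

\subsection{Necks between skew planes}
Given $k$-dimensional subspaces $P_0,P_1\subset\RR^n$ with $P_0\cap P_1=0$, let $\pi$ be the orthogonal projection onto $(P_0+P_1)^\perp\neq0$. Two disjoint affine planes with these directions are joined by a unique shortest segment. We denote its vector by $D$, and use its endpoints as origins in the two planes.

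On a complete minimal submanifold with planar ends, let $W^{2,p}_{-1/2}$ be the space of normal fields with $\langle y\rangle^{i+1/2}\nabla^iv\in L^p(\langle y\rangle^{-k}dy)$ for $i\le2$. We call these fields \emph{decaying}, and define $L^p_{-5/2}$ similarly. Since $2-k<-\frac12<0$, the operator $\cJ:W^{2,p}_{-1/2}\to L^p_{-5/2}$ is Fredholm, the elements of its kernel are $O(|y|^{2-k})$, and its range is the annihilator of its kernel; see \cite{Bar}.

\begin{prop}\label{prop:neck}
There is a non-empty, open, symmetric, $O(n)$-invariant set $\cO$ of pairs $(P_0,P_1)$ as above with the following property. Each pair of disjoint affine planes with directions in $\cO$ carries a properly embedded minimal submanifold $\cN\cong S^{k-1}\times\RR$, depending smoothly on the pair and equivariantly under similarities, such that:
\begin{enumerate}
\item[(a)] The ends of $\cN$ are graphs over the planes of $\gamma_i=f_i\Gamma+O(|y|^{1-k})$, with the corresponding derivative estimates. Here $f_0=-f_1=\mathsf c(P_0,P_1)|D|^{k-2}D$, and $\mathsf c$ is positive and symmetric.
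\item[(b)] $\cJ:W^{2,p}_{-1/2}\to L^p_{-5/2}$ is an isomorphism.
\item[(c)] For $c=(c_0,c_1)\in P_0^\perp\oplus P_1^\perp$ there is a Jacobi field $v_c$ that equals $c_i-(\sK c)_i\Gamma+O(|y|^{1-k})$ on the $i$th end. The map $\sK$ is symmetric, and $\langle\sK c,c\rangle$ is comparable to $|D|^{k-2}|\pi(c_0-c_1)|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Use coordinates $(y,x,z)\in\RR^k\times\RR^{n-k-1}\times\RR$. The catenoid in $\{x=0\}$ is asymptotic to two planes $z=\pm h$. Its Jacobi operator splits into the one for hypersurfaces and $n-k-1$ copies of $-\Delta$.

Its only decaying Jacobi fields come from the translations in $y$, as one sees by separating variables (compare \cite{FP}). The rotationally invariant solutions are spanned by vertical translation and dilation, whose limits on the two ends are linearly independent. In the first angular mode, the horizontal translations give a nowhere vanishing decaying solution, which excludes the higher modes by the maximum principle. These translation fields have non-zero leading terms $y_j|y|^{-k}$. By Green's formula, $\cJ$ therefore becomes surjective when we add to its domain the fields that are affine on the ends.

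For a small linear map $B:\RR^k\to\RR^{n-k-1}$, shear the upper end by $x=By$, using a cutoff. The result is invariant under $(y,x,z)\mapsto(-y,-x,z)$, whereas the horizontal translations change sign. We apply the implicit function theorem to invariant decaying perturbations, taken along a transverse bundle that is constant on each end. It gives minimal submanifolds $\cN_B$, smooth in $B$ and equivariant under $O(k)\times O(n-k-1)$. They are embedded, since they are close to the catenoid on compact sets and their ends stay near the heights $\pm h$. Any pair of disjoint planes with small non-zero principal angles is similar to the pair of asymptotic planes of some $\cN_B$. This defines $\cO$ and $\cN$.

The expansion in (a) follows from $\Delta\gamma_i=O(|\nabla\gamma_i|^2|\nabla^2\gamma_i|)$. Conservation of flux gives $f_0+f_1=0$, so $f_0\perp P_0+P_1$. By equivariance $f_0$ is parallel to $D$. The factor $\mathsf c$ depends only on the principal angles, and is positive by continuity from the catenoid.

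Surjectivity on the enlarged domain persists for small $B$. Differentiating $\cN$ with respect to the two planes yields Jacobi fields with arbitrary affine asymptotics. Hence $\cJ$ is already surjective on decaying fields, and so is injective as well. This is (b). Finally, translating the planes by $c_i$ changes $D$ by $\pi(c_1-c_0)$, and differentiating (a) gives (c).
\end{proof}

The next lemma says that only translations leave all springs unstretched.

\begin{lemm}\label{lemm:rigid}
Let $O,O'$ be small balls in the Grassmannian with $O\times O'\Subset\cO$. For square integrable $U(P)\in P^\perp$ and $U'(P')\in P'^\perp$,
\[
\inf_{v\in\RR^n}\Big(\int_O|U-v^\perp|^2+\int_{O'}|U'-v^\perp|^2\Big)\le C\iint_{O\times O'}|\pi(U-U')|^2 .
\]
The same holds if $U$ and $U'$ depend on further random variables that are independent given $(P,P')$, with laws depending only on $P$ and on $P'$ respectively.
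\end{lemm}

\begin{proof}
No non-zero vector of $P^\perp$ lies in $P+P'$ for an open set of $P'$. So $\int_{O'}\pi\,dP'\ge c$ on $P^\perp$, and symmetrically. This controls the conditional variances, and reduces the second assertion to the first. It also shows that the right-hand side is the quadratic form of an invertible multiplication operator plus an operator with smooth kernel. It thus suffices to identify the null space, whose elements are smooth.

For such an element, the affine planes $U(P)+P$ and $U'(P')+P'$ meet at one point $x(P,P')$. Fix $P'$, and write the nearby planes of the second family as graphs $y\mapsto By+\mathsf b(B)$ over $P'$. Differentiating the incidence relation at $B=0$ gives $d\mathsf b^*\xi=-\xi\otimes y$ for all $\xi\in(P+P')^\perp$, where $y$ is the $P'$-component of $x(P,P')$. As $P$ varies in an open set, these $\xi$ fill an open subset of $P'^\perp$. A linear map having an open set of eigenvectors is scalar, so $y$, and hence $x$, does not depend on $P$. By symmetry $x$ is a constant vector $v$.
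\end{proof}

\subsection{A stationary family of spheres}
If $V$ is stationary with smooth positive density, let $\cL_V$ be the Hessian at $X=0$ of the mass of $(\phi_X)_\#V$. It is a self-adjoint operator on vector fields that annihilates Killing fields. It is strongly elliptic, its symbol being the weighted average over $P$ of $|\xi^\top|^2|X^\perp|^2$. We call $V$ \emph{non-degenerate} if $\ker\cL_V$ consists of Killing fields.

\begin{prop}\label{prop:family}
Let $V_0$ be as in Theorem~\ref{thm:main}. There are a closed manifold $\cT$ with a smooth positive probability measure $m$, and a smooth family $\{S_t\}_{t\in\cT}$ of embedded $k$-spheres with orthonormal normal frames, with the following properties. Put $Z=\{(t,x):x\in S_t\}$ and $d\mu=dm\,d\!\operatorname{vol}_{S_t}$. Then the map $Z\to G_k(M)$, $(t,x)\mapsto T_xS_t$, is a surjective submersion. The image $V$ of $\mu$ is stationary and non-degenerate, and after normalization it is as close to $V_0$ as we wish.
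\end{prop}

\begin{proof}
\emph{Step 1: a non-degenerate density.} Identify planes with their projection matrices. Let $\Psi$ be the space of smooth $\psi$ with $\int\psi(x,P)P\,dP=0$ for every $x$. For $\psi\in\Psi$ with $|\psi|<1$, the density $1+\psi$ is stationary. Expanding the Jacobian, with $h$ the symmetric part of $\nabla X$, gives
\[
\langle\cL_{1+\psi}X,X\rangle=\langle\cL_1X,X\rangle+\int\psi\,q(h,P),\qquad q(h,P)=(\tr_Ph)^2-2\big|h|_{P\times P}\big|^2 .
\]
Choose $\psi$ to minimize $\dim\ker\cL_{1+\psi}$, and let $X$ be in the kernel. Then $\int\psi'q=0$ for all $\psi'\in\Psi$, since otherwise a small perturbation by $\psi'$ lowers the nullity. So $q(h,\cdot)$ is linear in $P$ at each point.

Given a $2$-plane, take $P=P''\oplus\RR e$, with $P''$ orthogonal to it and $e$ on its unit circle. Then $q=-h(e,e)^2$ plus a polynomial of degree two in $e$. The fourth Fourier coefficient of $h(e,e)^2$ must vanish, so $h(e,e)$ is constant on the circle. Thus $h=\sigma g$ for a function $\sigma$, and the flow of $X$ is conformal. As this flow preserves the total volume of $M$, we get $0=\langle\cL_1X,X\rangle=c\,k(k-n)\int\sigma^2$. Hence $X$ is Killing.

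By the analytic Fredholm theorem, $(1-s)V_0+s(1+\psi)$ is non-degenerate for $s$ outside a discrete subset of $(0,1]$. So there is a positive, stationary, non-degenerate density $\varrho$ close to $V_0$.

\emph{Step 2: spheres.} Let $\cT$ be the orthonormal frame bundle, with density proportional to $\varrho(t\RR^k)$. Let $S_*\subset\RR^{k+1}\subset\RR^n$ be the ellipsoid with semi-axes $(1,\dots,1,\delta)$, and put $S_t=\exp(a\,tS_*)$. For small $a$ these spheres are embedded and framed, and $Z\to G_k(M)$ is a surjective submersion. As $a\to0$, the normalized density of the image of $\mu$ converges smoothly to the fibrewise convolution of $\varrho$ with the distribution of the tangent planes of $S_*$. As $\delta\to0$ this converges smoothly to $\varrho$. We thus obtain a density $\varrho'$ arbitrarily close to $\varrho$ in $C^\infty$.

\emph{Step 3: exact stationarity.} By the implicit function theorem in $C^{2,1/2}$, there is a small $X$ at which the $L^2$-gradient of the mass of $(\phi_X)_\#\varrho'$ is a Killing field $\kappa$. Isometries preserve mass, so this gradient is orthogonal to a field of the form $\kappa+o(\|\kappa\|)$. Hence $\kappa=0$, and $X$ is smooth by elliptic regularity. We replace $S_t$ by $\phi_X(S_t)$. Non-degeneracy persists, since the nullity is upper semicontinuous and the Killing fields remain in the kernel.
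\end{proof}

We fix this family, and write $\cL=\cL_V$. The measure $\mu$ disintegrates over the volume of $M$ into smooth measures $\mu_x$ on the fibres $Z_x$. Stationarity means that $\int_{Z_x}H\,d\mu_x=0$ for all $x$. By the submersion property, the spheres that meet a ball of radius $\delta$ have measure at most $C\delta^{n-k}$. A covering argument gives, for a ball $B$ of radius $\rho\ge\delta$ in some $S_t$,
\begin{equation}\label{eq:one}
m\{t':d(S_{t'},B)\le\delta\}\le C\rho^k\delta^{n-2k}.
\end{equation}
If $\delta\le C\ep$ and $d(x,y)^2\le C\ep$, then also
\begin{equation}\label{eq:two}
m\{t':S_{t'}\text{ meets }B_\delta(y)\text{ and }B_{C\ep}(x)\}\le C\delta^{n-k}\Big(\frac{\ep}{\ep+d(x,y)}\Big)^{n-k},
\end{equation}
because the tangent planes of such a sphere near $y$ pass within $C\ep$ of $x$.

\subsection{Links and the balance of forces}
Fix a smooth, symmetric, $O(n)$-invariant function $0\le\omega\le1$, not identically zero, with compact support in $\cO\times(1,2)$. A \emph{link} $e$ between two spheres is a geodesic segment that is orthogonal to both at its \emph{feet} $p_{e,0},p_{e,1}$, and for which $\omega_e=\omega(P_0,P_1,|D|/\ep)>0$. Two spheres have a bounded number of links, since their planes are uniformly skew at a link. On a given sphere we write $p_e$ for the foot lying on it.

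Fix $S_t$ and let the second sphere have law $m$. By the coarea formula, the links have intensity
\begin{equation}\label{eq:intensity}
j(P,P')\,dD\,d\mu_x(z')\,d\!\operatorname{vol}_{S_t}(x),\qquad z'\in Z_x,\quad D\in(P+P')^\perp,
\end{equation}
up to a factor $1+O(\ep)$ and a displacement of $z'$ by $O(\ep)$. Here $j$ is the product of the sines of the principal angles. By invariance,
\[
\int\omega(P,P',|D|)\,j\,\mathsf c\,|D|^{k-2}D\otimes D\,dD=\mathfrak m(P,P')\,\pi
\]
for a symmetric function $\mathfrak m\ge0$. For a normal field $\xi$ on $Z$, set
\[
\cC\xi(z)=\int_{Z_x}\mathfrak m\,\pi\big(\xi(z)-\xi(z')\big)d\mu_x(z'),\qquad \cD(z)=\int_{Z_x}\mathfrak m\,\pi\,d\mu_x(z').
\]
The matrix $\cD$ is positive definite on normal spaces. On each fibre, $\cC$ is self-adjoint and differs from $\cD$ by a smoothing operator. By Lemma~\ref{lemm:rigid} and the connectedness of $SO(n)$, its kernel is $\{v^\perp:v\in T_xM\}$, to which $H$ is orthogonal. Hence there is a smooth field $\xi^0$ on $Z$ with
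\begin{equation}\label{eq:balance}
\cC\xi^0=-H .
\end{equation}

\section{Choosing the configuration}\label{sec:choice}

\subsection{Scales and sampling}
Put $b=\ep^{1/(k+2)}$ and $\alpha=b^\beta$. We take $\beta=\beta(k,n)>0$ so small that each positive power of $b$ met below beats the power of $\alpha$ that accompanies it. Define
\[
\ell=\ep^{1/2},\quad\lambda=b^k,\quad A=\alpha\lambda^2,\quad\tau=\alpha^{1/4}A,\quad E=\alpha A,\quad r=\alpha^{-2/(k-2)}b^{k+1}.
\]
Thus $E\ll\tau\ll A\ll\ep\ll r\ll\lambda\ll\ell$, and
\[
\ep^{k-1}r^{2-k}=E,\qquad \ep^{k-1}\lambda^{-k}=\lambda^2/\ep=b^{k-2}.
\]
The bumps will have width $\lambda$ and height $A$, and will separate the spheres by $\tau$. The necks will be cut off at radius $r$, and the displacement errors will be of size about $E$.

On a sphere, we identify normal fields with $\RR^{n-k}$-valued functions. Let $G=(-\Delta+\ell^{-2})^{-1}$, acting componentwise. Its kernel satisfies $|\nabla^iG|\le Cd^{2-k-i}e^{-cd/\ell}$. The displacement caused by one neck is bounded by a multiple of
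\[
\sG(x,y)=\ep^{k-1}(d(x,y)+r)^{2-k}e^{-cd(x,y)/\ell}.
\]
Direct integration gives
\begin{equation}\label{eq:G}
\sG\le E,\qquad\ep^{1-k}\int\sG\,dy\le C\ep,\qquad\ep^{1-k}\int\sG^2dy\le E^2 .
\end{equation}
Indeed, the last integral is $O(\ep^2\ell)=O(b^{1/2}\lambda^4)$ if $k=3$, and is $\lesssim Er^2$ if $k\ge4$.

Let $N=\lfloor\Lambda\ep^{k+1-n}\rfloor$, where the constant $\Lambda$ is fixed in Section~\ref{subsec:select}. Sample $2N$ spheres independently with law $m$, and call them \emph{sheets}. The first $N$ are \emph{left} sheets and the others \emph{right} sheets. Between sheets, we consider only the links from left to right. Two links \emph{conflict} if they have feet on a common sheet less than $20r$ apart. The connected components of this relation are called \emph{clusters}.

\begin{lemm}\label{lemm:count}
There is $K$, independent of $\Lambda$, such that the following hold with probability tending to one.
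\begin{enumerate}
\item[(a)] A ball of radius $\rho\ge\ep$ in $M$ meets $\lesssim1+N\rho^{n-k}$ sheets, and at most $CN\rho^{n-k}$ if $\rho\ge\ell$.
\item[(b)] For any $t\in\cT$, a ball of radius $\rho\ge\ep$ in $S_t$ contains the feet of $\lesssim1+\ep^{1-k}\rho^k$ links to sheets, and of at most $C\ep^{1-k}\rho^k$ if $\rho\ge\lambda$. In each ball of radius $\lambda$ of a sheet, $\ep^{k-1}\sum\omega_e\pi_e\ge c\lambda^k$ on $\RR^{n-k}$.
\item[(c)] The number of sheets within $\lambda^2$ of a ball of radius $\lambda$ of a given sheet is $\lesssim1$.
\item[(d)] Every cluster has at most $K$ links.
\end{enumerate}
\end{lemm}

\begin{proof}
Parts (a)--(c) follow from Bernstein's inequality on fine nets, using \eqref{eq:one}, \eqref{eq:intensity}, and $N\lambda^k\lambda^{2(n-2k)}\le\Lambda b^{(k-2)(n-2k-1)}\le\Lambda$.

For (d), fix $s$. A sufficiently large cluster contains $s$ sheets joined by a tree of links inside a ball of radius $C_sr$. By \eqref{eq:one}, the expected number of such trees is at most $CNr^{-k}(C_s\Lambda\ep^{1-k}r^k)^{s-1}$. As $\ep^{1-k}r^k=r^2/E\le b$, this tends to zero for a suitable $s=s(k,n)$.
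\end{proof}

\subsection{Links that cannot be used}
Put $\theta=b^{7/4}$. Two spheres form a \emph{degenerate pair} if they have points within $100r$ of each other at which all principal angles but one are at most $\theta$. We claim that for each $t$,
\begin{equation}\label{eq:deg}
N\,m\{t':(S_t,S_{t'})\text{ is degenerate}\}\le b^{k-1}\le E/\ep .
\end{equation}
To see this, cover $S_t$ by $C\rho^{-k}$ balls of radius $\rho=r/\theta$, noting that $\rho^2\le r$ and $\rho\le\theta$. For each ball, the direction of $S_{t'}$ is within $C\theta$ of an algebraic set of codimension $(k-1)(n-k-1)$. Given the direction, its position lies in a set of volume $C\rho\,r^{n-k-1}$. So the left-hand side of \eqref{eq:deg} is at most $C\ep^{1-k}(r/\ep)^{n-2k}\theta^{(k-1)(n-k)}$. Up to powers of $\alpha$, the exponent of $b$ here is $\frac34k^2-k-\frac34\ge k$ when $n=2k+1$, and it increases with $n$.

We \emph{discard} every sheet that belongs to a degenerate pair of sheets, and let $S$ be the disjoint union of the \emph{retained} ones. Put
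\[
\delta(\rho)=C_0\big(\ep^{k-1}(\rho+\ep)^{2-k}+\lambda^2\big),
\]
with $C_0$ large in terms of the necks. A link is \emph{spoiled} if one of its sheets is discarded. It is also spoiled if one of its sheets has a point, at distance $\rho\le10r$ from the foot, that is within $3\delta(\rho)$ of a third retained sheet.

\begin{lemm}\label{lemm:spoil}
The following are overwhelming.
\begin{enumerate}
\item[(a)] For each $x\in S$, the sum of $\sG(x,p_e)$ over the spoiled links of its sheet is $\lesssim E$. In particular, a ball of radius $\lambda$ in $S$ contains $\lesssim\alpha^2\ep^{1-k}\lambda^k$ feet of spoiled links.
\item[(b)] Let $F$ be a function on $Z$ supported over a ball of radius $C\ell$, with $|F|\le1$, and $1$-Lipschitz for $d_Z+\ell^{-1}d_M$. Then $\big|\frac1{2N}\int_SF-\int F\,d\mu\big|\le\alpha\ell^n$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Fix a sheet $S_i$ and $x\in S_i$. Let $\varphi(t_j,t_l)$ be the sum of $\sG(x,p_e)$ over those links $e$ from $S_i$ to $S_j$ for which one of the following holds: $(S_j,S_l)$ is degenerate; or $(S_i,S_l)$ is not degenerate and $S_l$ spoils $e$ as a third sheet. We check the hypotheses of (P2) with $B\lesssim E$.

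Clearly $\varphi\le CE$. By \eqref{eq:one}, the expected number of third sheets that spoil a given link is at most
\[
C\sum_{\rho\le10r\text{ dyadic}}N\rho^k\delta(\rho)^{n-2k}\lesssim\alpha^{-2}r^2/\ep\le E/\ep .
\]
Together with \eqref{eq:deg} and \eqref{eq:G}, this gives all the required bounds except one. It remains to estimate the expectation in $t_j$ for a fixed third sheet $S_l$ that does not form a degenerate pair with $S_i$.

For $\ep\le\rho\le50r$, let $Y_\rho=\{y\in S_i:d(y,S_l)\le\rho\}$. Consider a ball of radius $\ell|\log\ep|^2$ in $S_i$ that meets $Y_\rho$. On it, the differential of a defining function of $S_l$ varies by $o(\theta)$, and has two singular values at least $c\theta$. So in this ball, $Y_\rho$ lies within $C\rho/\theta$ of a Lipschitz graph of dimension $k-2$. The integral of $\ep^{1-k}\sG(x,\cdot)$ over the $10r$-neighborhood of $Y_\rho$ is therefore
\begin{equation}\label{eq:sublevel}
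\lesssim(\rho/\theta+r)^2 .
\end{equation}
Suppose a link is spoiled at a point of $S_i$, or at a point with $\rho\le C\ep$. Then its foot is within $10r$ of $Y_{C\ep}$. Such links contribute $\lesssim(\ep/\theta+r)^2\le Cb^{1/2}\lambda^2\le E$.

Now consider the links spoiled at a point of $S_j$ at dyadic distance $\rho\ge C\ep$ from the foot. Their feet on $S_i$ lie in $Y_{2\rho}$. In a ball of radius $C\rho$, cover $S_i$ by balls of radius $\ep$ and $S_l$ by balls of radius $\delta(\rho)$, and apply \eqref{eq:two}. We find that the expected number of these feet in the ball is at most $C\ep^{1-k}\rho^k\,\delta(\rho)/\rho$. Since $\rho\,\delta(\rho)\le C\alpha^{-2}\ep^2$, their contribution is $\lesssim\alpha^{-2}(\ep/\theta)^2+r^2\le E$, by \eqref{eq:sublevel}.

(b) Approximate $F$ by a function that is constant on boxes of size $\alpha^2$ in the stated metric. There are $\alpha^{-C}$ boxes, and $N\ell^{n-k}\ge c/\ep$. So Bernstein's inequality gives the estimate for all $2N$ sheets. By \eqref{eq:deg} and (P2), the discarded sheets that meet the ball number $\lesssim bN\ell^{n-k}$.
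\end{proof}

\subsection{Separating the sheets}
Fix a smooth partition of unity $\{\chi_Q\}$ at scale $\lambda$ on $S_*$, and transfer it to all spheres. From now on the index $Q$ also specifies the sheet. We deform all sampled sheets to the graphs of
\[
\psi=A\sum_Q\sigma_Qv_Q\chi_Q,\qquad\sigma_Q\in\{\pm1\},\quad v_Q\in\RR^{n-k},\quad|v_Q|\le1 .
\]

\begin{lemm}\label{lemm:bump}
Assuming Lemma~\ref{lemm:count}(c), the $v_Q$ can be chosen so that, for every choice of signs, distinct deformed sheets are at least $\tau$ apart.
\end{lemm}

\begin{proof}
We use the following estimate of Yomdin type. Let $F:B^k\to\RR^{n-k}$ satisfy $\|F\|_{C^q}\le L$, where $L\ge1$, and let $\eta<1$. Then the $\eta$-neighborhood of the image of $F$ meets the unit ball in measure at most $C_q(L/\eta)^{k/q}\eta^{n-2k}$. To prove it, divide $B^k$ into cubes of side $(\eta/L)^{1/q}$ and replace $F$ on each by a Taylor polynomial. The image of such a polynomial is semialgebraic of dimension at most $k$ and bounded complexity. So a bounded part of it is covered by $C_q\eta^{-k}$ balls of radius $\eta$ \cite{YC}.

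Choose the $v_Q$ independently and uniformly in the unit ball. Consider $Q,Q'$ on different sheets, with supports within $\lambda^2$ of each other. Declare the pair \emph{bad} if, for some signs, the deformed sheets over $\{\chi_Q\ge c\}$ and over $\operatorname{supp}\chi_{Q'}$ come within $\tau$. Only boundedly many signs matter. Fix them, and fix all vectors other than $v_Q$.

Let $(x,\mathsf n)$ be the Fermi coordinates, about the first undeformed sheet, of a point on the second deformed sheet. If the pair is bad, then $\sigma_Qv_Q$ is within $C\tau/A$ of a value of
\[
F=\chi_Q(x)^{-1}\Big(\mathsf n/A-\sum_{Q''\ne Q}\sigma_{Q''}v_{Q''}\chi_{Q''}(x)\Big)
\]
at a point where $\chi_Q\ge c/2$. We modify $\chi_Q^{-1}$ smoothly elsewhere, and rescale the variable by $\lambda$. Then $\|F\|_{C^q}\le C_q/A$. For $q$ large, the pair is thus bad with probability at most $\alpha^{1/8}$. By Lemma~\ref{lemm:count}(c), each such event shares variables with $\lesssim1$ others, so (P3) applies.
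\end{proof}

\subsection{Selecting the necks}\label{subsec:select}
A link is a non-degenerate critical point of the squared distance, so it persists on the deformed sheets. Its feet and its vector change by $O(A)$, and its planes by $O(A/\lambda)$. In normal coordinates at its left foot, let $\cN_e$ be the neck for the two tangent planes of the deformed sheets. Let $\chi_r$ be a radial cutoff equal to $1$ for $|y|\le r$ and to $0$ for $|y|\ge2r$. On each end put
\[
\Phi_e=\Delta(\chi_r\gamma)-\chi_r\Delta\gamma ,
\]
and regard $\Phi_e$ as a function on the corresponding sheet. It is supported in $\{r\le|y|\le2r\}$ and satisfies $|\nabla^i\Phi_e|\le C\ep^{k-1}r^{-k-i}$. Its integral is the force $f$ of Proposition~\ref{prop:neck}(a), up to a relative error $O((\ep/r)^{2k-2}+\lambda)$. In particular $|G\Phi_e(x)|\le C\sG(x,p_e)$.

We also need the smoothing operator
\[
\sA u=\sum_Q\chi_Q\frac{\int\chi_Qu}{\int\chi_Q},\qquad\text{and we put}\quad c_{e,i}=\sA u(p_{e,i}).
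\]

\begin{prop}\label{prop:select}
For small $\ep$ there are sheets satisfying Lemmas~\ref{lemm:count} and~\ref{lemm:spoil}, a deformation $\psi$ as in Lemma~\ref{lemm:bump}, and a set of unspoiled, pairwise non-conflicting \emph{selected} links, such that:
\begin{enumerate}
\item[(a)] On $S$, the function $u^0=G\big(H+\Delta\psi+\sum_{\rm sel}\Phi_e\big)$ satisfies $|u^0|\lesssim E$.
\item[(b)] In each ball of radius $\lambda$ of $S$, we have $\ep^{k-1}\sum_{\rm sel}\pi_e\ge c\lambda^k$.
\item[(c)] For every $u$ on $S$, extended by zero to the discarded sheets,
\[
\ep^{k-1}\sum_{\rm all}\omega_e|\pi_e(c_{e,0}-c_{e,1})|^2\le C\ep^{k-1}\sum_{\rm sel}|\pi_e(c_{e,0}-c_{e,1})|^2+\alpha\int_S|u|^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Using the data of the undeformed links, define
\[
\xi=\frac{2K}{\Lambda}\big(\xi^0-\cD^{-1}\Delta\psi\big),\qquad
\mathsf p_e=\frac{\omega_e}{2K}\Big(1+\frac D\ep\cdot\big(\xi(p_{e,0})-\xi(p_{e,1})\big)\Big).
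\]
Since $|\Delta\psi|\le C\alpha$, we can fix $\Lambda$ so that the last factor lies in $[\frac12,\frac32]$. Choose the sheets, then the $v_Q$, then independent uniform signs. Finally, independently in each cluster, select at most one link, each unspoiled $e$ being selected with probability $\mathsf p_e$. Parts (b) and (c) follow from (P1), Lemma~\ref{lemm:count}(b) and Lemma~\ref{lemm:spoil}(a).

For (a) it suffices to treat one point $x$ of a fine net, with overwhelming probability. All sums below run over the links of the sheet of $x$. By \eqref{eq:G} and Lemma~\ref{lemm:count}(b),
\[
\sum\sG(x,p_e)\lesssim\ep,\qquad\sum\sG(x,p_e)^2\lesssim E^2 .
\]
Hoeffding's inequality for the selection, and Lemma~\ref{lemm:spoil}(a), give $|u^0(x)-U(\sigma)|\lesssim E$, where
\[
U(\sigma)=G\Big(H+\Delta\psi+\sum_{\rm all}\mathsf p_e\Phi_e\Big)(x).
\]
Regard the $\sigma_Q$ as variables in $[-1,1]$. Each link depends on boundedly many of them. The probability $\mathsf p_e$ is affine, with derivatives $O(\alpha)$. The first and second derivatives of $\Phi_e$ have relative size $A/\ep$ and $(A/\ep)^2$. Hence
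\[
\Big|U(\sigma)-U(0)-\sum_Q\sigma_QU_Q\Big|\lesssim\alpha\cdot\frac A\ep\cdot\ep=E,\qquad U_Q=\partial_{\sigma_Q}U(0).
\]
By Hoeffding's inequality for the signs, it remains to show that $|U(0)|\lesssim E$ and $\sum|U_Q|^2\lesssim E^2$. The events used for this involve only the sheets, and we impose them before choosing the $v_Q$.

Given the sheet of $x$, the quantity $U(0)$ is a constant plus a sum of independent contributions of the opposite sheets. We compute its mean by \eqref{eq:intensity}. The constant term of $\mathsf p_e$ contributes a force that is odd in $D$, and the other term contributes $\cC\xi^0$. By \eqref{eq:balance}, the mean of the source is thus $O(E/\ep)$, and that of $U(0)$ is $O(E)$. Bernstein's inequality and \eqref{eq:G} give $|U(0)|\lesssim E$.

Suppose $Q$ lies on another sheet. Then $U_Q$ involves a bounded number of links, each contributing at most $C\sG(x,p_e)$. The squares of these $U_Q$ sum to $\lesssim E^2$.

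Suppose $Q$ lies on the sheet of $x$. Then $U_Q$ is the value at $x$ of $G$ applied to
\[
\Big[Av_Q\Delta\chi_Q+\sum(\partial_{\sigma_Q}\mathsf p_e)\Phi_e\Big]+\sum\mathsf p_e\,\partial_{\sigma_Q}\Phi_e .
\]
The bracket is linear in $v_Q$, so we may replace $v_Q$ by a fixed basis vector. By the definition of $\cD$, the mean of the bracket over the opposite sheets is $O(\alpha r/\lambda)$. By Bernstein's inequality, its deviation from the mean contributes to $|U_Q|^2$ an amount
\[
\lesssim\ep^{1-k}\int_{\operatorname{supp}\chi_Q}\sG^2+\sup_{\operatorname{supp}\chi_Q}\sG^2,
\]
and these amounts sum to $\lesssim E^2$. The mean of the bracket and the last sum contribute to $|U_Q|$ an amount
\[
\lesssim\Big(\frac{\alpha r}\lambda+\frac A\ep\Big)\lambda^2\Big(1+\frac{d(x,Q)}\lambda\Big)^{2-k}e^{-cd(x,Q)/\ell}.
\]
The first factor is at most $Cb/\alpha$. So the squares sum to $\lesssim\alpha^{-2}b^2\lambda^4$ if $k\ge4$, with an extra factor $\ell/\lambda=b^{-1/2}$ if $k=3$. In both cases the sum is less than $E^2$.
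\end{proof}

\section{Analytical tools (I): The network of springs}\label{sec:model}

Fix the configuration of Proposition~\ref{prop:select}. For functions on $S$ we use the inner product $\langle u,v\rangle=\frac1{2N}\int_Su\cdot v$. With $\sK_e$ the matrix of Proposition~\ref{prop:neck}(c) for $\cN_e$, define
\[
\langle\cK u,u\rangle=\frac{\ep}{2N}\sum_{\rm sel}\langle\sK_ec_e,c_e\rangle,\qquad
\cE(u)=\ell^2\|\nabla u\|^2+\langle\cK u,u\rangle+\alpha\|u\|^2 .
\]
The symmetric operator $\cK$ is bounded on $L^2$ and on $L^\infty$, and it couples only points within $C\lambda$ of each other. By Proposition~\ref{prop:select}(b), on each sheet of $S$ we have
\begin{equation}\label{eq:sheet}
\int|v|^2\le C\int\ell^2|\nabla v|^2+C\ep^{k-1}\sum_{\rm sel}|\pi_e\sA v(p_e)|^2 .
\end{equation}

Choose a smooth partition of unity of $M$ at scale $\ell$, each member of which equals $1$ on some ball of radius $c\ell$. Multiplying by local orthonormal frames gives vector fields $Y_\nu$. We define the \emph{net forces} of a normal field $h$ by
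\[
F_\nu(h)=\ell^{-n}\langle h,Y_\nu\rangle .
\]

\subsection{A Poincar\'e inequality}
\begin{prop}\label{prop:poincare}
For every $u\in H^1(S)$ there is a linear combination $Y$ of the $Y_\nu$ with
\[
\|u-Y^\perp\|^2+\ell^2\int_M\sup_{B_{C\ell}(x)}\big(|\nabla Y|^2+|Y|^2\big)dx\le C\cE(u).
\]
\end{prop}

\begin{proof}
\emph{Step 1: from the sample to the whole family.} For functions $v$ on $S_t$ and $v'$ on $S_{t'}$, put
\[
q_{t,t'}(v,v')=N\ep^{k-1}\sum_e\omega_e\big|\pi_e\big(\sA v(p_{e,0})-\sA v'(p_{e,1})\big)\big|^2,
\]
summed over the links of the two spheres. For probability measures $m_1,m_2$ on $\cT$ and families of functions $v_t,v'_{t'}$, let
\[
\cE_{m_1,m_2}(v,v')=\iint q\,dm_1dm_2+\int\!\!\int_{S_t}(\ell^2|\nabla v|^2+\alpha|v|^2)dm_1+\int\!\!\int_{S_{t'}}(\ell^2|\nabla v'|^2+\alpha|v'|^2)dm_2 .
\]
Let $m_L,m_R$ be the empirical measures of the two halves of the sample. By Proposition~\ref{prop:select}(c), $\cE_{m_L,m_R}(u_L,u_R)\le C\cE(u)$.

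For a single sphere $S_{t'}$, minimize over $v'$ the terms that involve it. This gives a non-negative quadratic form in finitely many averages of $u_L$. Taking $v'=0$ shows that its norm is at most $CNb$, and that its $m$-average has norm at most $C$. By (P1), its averages over $m_R$ and over $m$ differ by $\lesssim b^{1/2}\|u_L\|^2$. So there is a function $\tilde u'$ on $Z$ with $\cE_{m_L,m}(u_L,\tilde u')\le C\cE(u)$.

The forms are Lipschitz in $t'$ with constant $\ep^{-C}$. So we may take $\tilde u'$ to be constant in $t'$ on the pieces of a fixed partition of $\cT$ into $\ep^{-C}$ sets. We can then repeat the argument for the left sheets, and obtain $\tilde u$ on $Z$ with $\cE_{m,m}(\tilde u,\tilde u')\le C\cE(u)$. The two overwhelming events used here involve only the sheets, and we include them among those imposed in Section~\ref{sec:choice}.

\emph{Step 2: rigidity at scale $\ep$.} Fix $O$, $O'$ and $D_0\in\RR^n$ near a configuration at which $\omega>0$, and a small constant $\delta$. For a frame $\mathsf f$ at $x$, let $\Omega_{\mathsf f}\subset Z$ consist of the points over $B_{\delta\ep}(x)$ with plane in $\mathsf fO$. Let $\Omega'_{\mathsf f}$ consist of those over $B_{\delta\ep}(\exp_x\ep\mathsf fD_0)$ with plane in $\mathsf fO'$. Every pair in $\Omega_{\mathsf f}\times\Omega'_{\mathsf f}$ lies within $C\ep$ of the feet of a link with $\omega_e\ge c$. Using also $\|v-\sA v\|\le C\lambda\|\nabla v\|$, we get
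\[
\int\fint_{\Omega_{\mathsf f}}\fint_{\Omega'_{\mathsf f}}|\pi(\tilde u-\tilde u')|^2\,d\mathsf f\le C\cE(u).
\]
Here and below, the errors caused by parallel transport are absorbed by the terms with $\alpha$.

By Lemma~\ref{lemm:rigid}, there is for each $\mathsf f$ a vector $v_{\mathsf f}$ whose normal parts approximate $\tilde u$ on $\Omega_{\mathsf f}$ and $\tilde u'$ on $\Omega'_{\mathsf f}$. The mean square error is bounded by a multiple of the integrand above. For frames that differ by a small rotation and a small multiple of $\ep$, the sets $\Omega_{\mathsf f}$ overlap in a definite proportion. So the vectors agree up to the sum of the two errors. Any two positively oriented frames over a ball of radius $C\ep$ are joined by a bounded chain of such steps, and we average over chains. Thus $\tilde u'$ is approximated over each such ball by a single vector. If $X(x)$ is the best approximating vector over $B_\ep(x)$, then
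\begin{equation}\label{eq:X}
\int_Z\sup_{d(y,z)\le C\ep}|\tilde u'(z)-X(y)^\perp|^2d\mu(z)+\alpha\int_M|X|^2\le C\cE(u).
\end{equation}

\emph{Step 3: regularity at scale $\ell$.} Work in a chart, after multiplying $X$ by a fixed cutoff. A sphere through $x$ with tangent plane $P$ passes within $C\ep$ of $x+y$, for $y\in P$ with $|y|\le\ell$. By \eqref{eq:X} and the bound on $\ell\nabla\tilde u'$,
\[
\iint\fint_{P\cap B_\ell}\operatorname{dist}\big(X(x+y)-X(x),P\big)^2dy\,dP\,dx\le C\cE(u).
\]
Given a frequency $\zeta$, at least half of the planes satisfy both $|P\zeta|\ge c|\zeta|$ and $\operatorname{dist}(\hat X(\zeta),P\otimes\mathbb C)\ge c|\hat X(\zeta)|$. Plancherel's theorem gives $\int\min(1,\ell^2|\zeta|^2)|\hat X|^2\le C\cE(u)$. Therefore $\int\fint_{B_{C\ell}(x)}|X(y)-X(x)|^2dy\,dx\le C\cE(u)$.

Let $Y$ be the combination of the $Y_\nu$ whose coefficients are the local averages of $X$. It satisfies the asserted bound on $\nabla Y$ and $Y$, and $\int|\tilde u'-Y^\perp|^2d\mu\le C\cE(u)$.

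\emph{Step 4: back to the sample.} By \eqref{eq:intensity}, the inequality \eqref{eq:sheet} also holds with $\int q_{t,t'}(v,0)dm(t')$ in place of the sum. Apply this on the left sheets to $v=u-Y^\perp$, and use
\[
q(u-Y^\perp,0)\le3q(u,\tilde u')+3q(0,\tilde u'-Y^\perp)+3q(Y^\perp,Y^\perp).
\]
By the previous steps and Lemma~\ref{lemm:count}(a),(b), each term on the right has integral at most $C\cE(u)$ against $dm_L\,dm$. This proves the estimate on the left sheets. On the right sheets it follows in the same way from \eqref{eq:sheet} itself.
\end{proof}

\subsection{Expansion}
Divide each sphere into \emph{blocks} of diameter and inradius comparable to $\ell$. Put $\mathsf d=\ep^{1-k}\ell^k$, so that a block carries at most $C\mathsf d$ links. For a set $\mathcal U$ of blocks of sheets, let $\vartheta(\mathcal U)=|\mathcal U|/(N\ell^{n-k})$.

\begin{lemm}\label{lemm:expand}
The following is overwhelming, and we assume it too. Let $\mathcal U$ be a set of blocks of one half of the sample, within a ball of radius $C\ell$. Let $\mathcal U'$ be a set of blocks of the other half. Then the number of links between them is
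\[
\lesssim\mathsf d\,\big(|\mathcal U||\mathcal U'|\,(\vartheta(\mathcal U)^{k/n}+\alpha)\big)^{1/2}.
\]
\end{lemm}

\begin{proof}
For a function $f$ on the blocks of the first half, and a sphere $S_{t'}$, consider $\sum_{U'\subset S_{t'}}(\mathsf d^{-1}\sum_ef(U_e))^2$. Here $e$ runs over the links from the block $U'$ to the first half, and $U_e$ is the block of the other foot. By the Cauchy--Schwarz inequality and Lemma~\ref{lemm:count}(b), this form has norm at most $C/\mathsf d$, and $N$ times its mean has norm at most $C$. By (P1), its sum over the second half differs from the mean by at most $\alpha\sum f^2$.

Take for $f$ the indicator of $\mathcal U$. By \eqref{eq:two}, the mean of the sum is at most
\[
CN^{-1}\ell^{-2k}\iint_{\mathcal U\times\mathcal U}(\ep+d(x,y))^{k-n}dx\,dy .
\]
Split the inner integral at $d(x,y)=\rho$. By Lemma~\ref{lemm:count}(a), it is $\lesssim N\rho^k+\ep^{2k-n}+|\mathcal U|\ell^k\rho^{k-n}$. With $\rho=\vartheta^{1/n}\ell$, the mean is $\lesssim|\mathcal U|(\vartheta^{k/n}+1/\mathsf d)$. The Cauchy--Schwarz inequality over $\mathcal U'$ finishes the proof.
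\end{proof}

\subsection{The sup-norm estimate}
Put $T=\alpha^{-\delta_0}$, where $\delta_0=\delta_0(n)>0$ is small. Exponents of $T$ will depend only on $n$.

\begin{prop}\label{prop:model}
Suppose $|h|\le1$ on $S$ and $|F_\nu(h)|\le1/T$ for all $\nu$. Then there is $u$ with
\[
|-\ell^2\Delta u+\cK u-h|\le C/T,\qquad|u|\le CT^{(n+3)/2}.
\]
\end{prop}

\begin{proof}
Define $Y^T_\nu$ and $F^T_\nu$ like $Y_\nu$ and $F_\nu$, but at scale $T\ell$, and put $\Pi u=\sum F^T_\nu(u)(Y^T_\nu)^\perp$. On balls of radius $CT\ell$, approximate the field $Y$ of Proposition~\ref{prop:poincare} by constant vectors. By Lemma~\ref{lemm:spoil}(b), the numbers $F_\nu^T(v^\perp)$ control a constant vector $v$. Hence $\|u\|^2\le CT^2\cE(u)+C\langle\Pi u,u\rangle$. As $\alpha\ll T^{-2}$, the operator $L=-\ell^2\Delta+\cK+T^{-2}\Pi$ satisfies
\[
\langle Lv,v\rangle\ge c\big(\cE(v)+T^{-2}\|v\|^2\big).
\]
We solve $Lu=h$.

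\emph{Step 1: local $L^2$ bounds.} Let $\eta=\exp(-\delta\,d(\cdot,x_0)/T\ell)$, with $\delta$ a small constant, and put $v=\eta u$. Conjugation by $\eta$ changes the quadratic form of $L$ by at most $C(\delta T^{-2}+\lambda/\ell)\|v\|^2$. So $\cE(v)+T^{-2}\|v\|^2\le C\langle\eta h,v\rangle$. Also $|F_\nu(\eta h)|$ is at most $C/T$ times the value of $\eta$ on the support of $Y_\nu$. Applying Proposition~\ref{prop:poincare} to $v$ gives
\[
\langle\eta h,v\rangle\le C\|\eta\|\big(\cE(v)^{1/2}+T^{-1}\|v\|\big).
\]
It follows that $\|v\|\le CT\|\eta\|$. Thus on every ball of radius $T\ell$,
\begin{equation}\label{eq:L2}
\frac1{2N}\int_{S\cap B_{T\ell}}|u|^2\le CT^2(T\ell)^n .
\end{equation}
Hence $|\Pi u|\le CT$, which is the first assertion.

\emph{Step 2: propagation of large values.} Let $\mathsf m=\max|u|$, which we may assume exceeds $T$. The equation gives $|\nabla u|\le C\mathsf m/\ell$. On one sheet, move to the right-hand side the terms of $\cK u$ that involve the other feet $p_e'$. Testing with $e^{-cd(\cdot,U)/\ell}u$ and using \eqref{eq:sheet}, we get for each block $U$
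\[
\fint_U|u|^2\le C+\frac C{\mathsf d}\sum_{\rm sel}e^{-cd(p_e,U)/\ell}|\sA u(p'_e)|^2 .
\]
If $\sup_U|u|\ge a\mathsf m$, the left-hand side is at least $ca^{k+2}\mathsf m^2$. So there is $a'>0$, depending only on $a$, such that at least $a'\mathsf d$ links of this sheet within $\ell/a'$ of $U$ have $|u(p'_e)|\ge a'\mathsf m$.

Let $\mathcal U_0$ consist of a block where the maximum is attained. Let $\mathcal U_{i+1}$ be the set of blocks reached from $\mathcal U_i$ by the links just described. We apply Lemma~\ref{lemm:expand} to $\mathcal U_{i+1}$ and to the set of blocks within $C_i\ell$ of $\mathcal U_i$ on the same sheets. This gives
\[
\vartheta(\mathcal U_{i+1})\gtrsim\min\big\{\vartheta(\mathcal U_i)/\alpha,\ \vartheta(\mathcal U_i)^{1-k/n}\big\}.
\]
Since $\vartheta(\mathcal U_0)\ge\ep^C$, we reach $\vartheta(\mathcal U_i)\ge1/T$ after a number of steps independent of $\ep$. All blocks of $\mathcal U_i$ lie in a ball of radius $C\ell$, and $\fint|u|^2\ge c\,\mathsf m^2$ on each. Now \eqref{eq:L2} gives $\mathsf m^2/T\le CT^{n+2}$.
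\end{proof}

\section{Analytical tools (II): The glued submanifold}\label{sec:glue}

\subsection{Weights and potentials}
On $S$, let $\rho$ be $\ep$ plus the distance to the nearest selected foot on the same sheet. Put $r_1=\sqrt{\ep r}$, and
\[
W=1+\ep^{k-1}\rho^{-k},\qquad W'=1+\ep^{k-1}(\rho+r_1)^{-k},\qquad
\|h\|_W=\sup_x\frac1{W(x)}\Big(\fint_{B_\ep(x)}|h|^p\Big)^{1/p}.
\]
By Lemma~\ref{lemm:count}(b), $W$ is comparable, up to logarithms, to $1$ plus the sum of the corresponding terms over all feet. In particular its average over any ball of radius at least $\lambda$ is $\lesssim1$.

\begin{lemm}\label{lemm:potential}
If $\|h\|_{W'}\le1$, then
\[
|\sA h|\lesssim1,\quad|\nabla Gh|\lesssim\alpha,\quad\|\nabla^2Gh\|_{W'}\lesssim1,\quad|G(h-\sA h)|\lesssim\alpha\ep .
\]
\end{lemm}

\begin{proof}
The first bound was just noted. Integrating the kernel gives $|\nabla Gh|\lesssim\ell+(\ep/r_1)^{k-1}$. For the Hessian, use the $L^p$ estimate at scale $\ep$, together with $\int(d(x,y)+\ep)^{-k}W'(y)dy\lesssim W'(x)$.

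Finally, $h-\sA h$ is a sum of pieces of integral zero, one on each $\operatorname{supp}\chi_Q$. The pieces within $C\lambda$ of $x$ contribute $\lesssim\lambda^2+\ep^{k-1}r_1^{2-k}$. The others contribute $\lesssim\lambda\int|\nabla G|\lesssim\lambda\ell$.
\end{proof}

The source of $u^0$ is smooth at scale $r$ and bounded by a multiple of $W''=1+\ep^{k-1}(\rho+r)^{-k}\le2E/r^2$. The same estimates, and interpolation with $|u^0|\lesssim E$, give
\begin{equation}\label{eq:u0}
|\nabla u^0|\lesssim E/r,\qquad|\nabla^{2+i}u^0|\lesssim r^{-i}W'' .
\end{equation}

\subsection{The approximate solution}
For a selected link $e$, use the coordinates of Section~\ref{subsec:select}. Near the foot, the graph of $\psi+u^0$ over each of the two sheets is the graph of a function $s_i$ over the corresponding asymptotic plane of $\cN_e$. Choose $R_0$ so that the ends of $\cN_e$ are graphs for $|y|\ge R_0\ep$. Let $\zeta$ be a cutoff that vanishes for $|y|\le R_0\ep$ and equals $1$ for $|y|\ge2R_0\ep$.

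For $|y|\le4r$ we replace the two graphs by $\cN_e$, with $\gamma_i$ changed to $\chi_r\gamma_i+\zeta s_i$. We call this piece the \emph{zone} of $e$, and its part $|y|\le2R_0\ep$ the \emph{core}. Doing so for every selected link gives a closed immersed submanifold $\Sigma$.

Outside the cores, we identify $\Sigma$ with a subset of $S$, and identify the normal bundles by projecting the frames. We extend $\rho$ and $W$ to the cores by $\rho\approx\ep$. A function on $S$, multiplied by $\zeta$, is regarded as a normal field on $\Sigma$. The second fundamental form satisfies $|\nabla^i\mathrm{II}|\lesssim\ep^{-i}W$.

\begin{lemm}\label{lemm:approx}
\begin{enumerate}
\item[(a)] $\|H_\Sigma\|_W\lesssim E/\ep$.
\item[(b)] Points of $\Sigma$ within $\tau/2$ of each other in $M$ are within $C\tau$ of each other in $\Sigma$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) The slope of $\psi+u^0$ is $\lesssim A/\lambda+E/r\le E/\ep$. So the mean curvature of its graph is
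\[
H+\Delta\psi+\Delta u^0=\ell^{-2}u^0-\sum_{\rm sel}\Phi_e,
\]
up to an error $\lesssim(E/\ep)W$. This settles the region outside the zones.

In a zone, $|\nabla s_i|\lesssim r+E/r$ and $|\nabla^2s_i|\lesssim E/r^2$. Since the graph of $\gamma_i$ is minimal, adding $\chi_r\gamma_i$ to $s_i$ adds $\Phi_e$ to the mean curvature, up to three kinds of errors. There are the cross terms $|\nabla s_i|W+(\ep/\rho)^{k-1}|\nabla^2s_i|$, the cubic terms in $\gamma_i$ on $\{r\le|y|\le2r\}$, and the terms $O(rW)$ from the metric. All are $\lesssim(E/\ep)W$. In the core, $|s_i|\lesssim E$, so $|\nabla^2(\zeta s_i)|\lesssim E/\ep^2$, which is admissible too.

(b) Outside the zones, $\Sigma$ is within $\lesssim E$ of the deformed sheets. These are uniformly embedded and $\tau$ apart, which settles the case of two points outside the zones.

A zone, together with its own two sheets, is locally a small $C^1$ perturbation of an embedded neck from a compact family, up to scale. The claim therefore holds within their union. Two zones that share a sheet are at least $r$ apart in $M$.

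In the remaining case, one point lies in the zone of $e$, and the other lies over a third sheet or in a zone with two other sheets. Each point of a zone is within $\delta(\rho')$ of a point of one of its undeformed sheets at some distance $\rho'\le10r$ from the foot. A point outside the zones is within $\lambda^2$ of its sheet. We may assume that the first of our two points has the larger of these bounds. Then a third retained sheet passes within $3\delta(\rho')$ of the corresponding point, so $e$ is spoiled. This is a contradiction.
\end{proof}

We record how the Jacobi operator $\cJ$ of $\Sigma$ compares with its models. For a graph, the coefficients of $\cJ$ of orders two, one and zero are smooth functions of the slope. They are multiplied respectively by $1$, by second derivatives, and by third derivatives or squares of second derivatives of the graph function. The metric and the frames add bounded coefficients of lower order. So \eqref{eq:u0} gives, for $|y|\ge R_0\ep$ and outside the zones,
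\begin{equation}\label{eq:J1}
|(\cJ+\Delta)u|\lesssim\big(\alpha+(\ep/\rho)^{k-1}\big)|\nabla^2u|+W|\nabla u|+\big(\alpha/\ep+1/\rho\big)W|u| .
\end{equation}
In a zone, let $\cJ_e$ be the Jacobi operator of $\cN_e$. Comparing coefficients gives
\begin{equation}\label{eq:J2}
\|(\cJ-\cJ_e)v\|_W\lesssim\alpha\quad\text{if}\quad|v|\le\ep,\ \ |\nabla v|\le(\ep/\rho)^{k-1},\ \ \|\nabla^2v\|_W\le1 .
\end{equation}

For normal fields on $\Sigma$ and vector fields on $M$ we use the norms
\[
\|w\|_*=\ep^{-1}\sup|w|+\sup|\nabla w|+\|\nabla^2w\|_W,\qquad\|X\|_*=\|X\|_{C^2}+\ell\|X\|_{C^3}.
\]
Let $\varphi_{e,i}$ be the function $\Delta(\chi_r\Gamma)$ on the annulus $\{r\le|y|\le2r\}$ about $p_{e,i}$. It has integral $1$.

\begin{lemm}\label{lemm:lift}
Let $u$ on $S$ satisfy $|u|\le\ep$, $|\nabla u|\le\alpha$ and $\|\nabla^2u\|_{W'}\le1$. Suppose there are vectors $c_{e,i}$ with $|u-c_{e,i}|\le\alpha\ep$ within $5r$ of $p_{e,i}$. Then there is a normal field $\hat u$, linear in $(u,c)$, with $\|\hat u\|_*\lesssim1$ and
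\[
\Big\|\cJ\hat u+\Delta u-\sum(\sK_ec_e)_i\varphi_{e,i}\Big\|_W\lesssim\alpha .
\]
\end{lemm}

\begin{proof}
Let $\hat u=u$ outside the zones. On the $i$th end of a zone, put
\[
\hat u=\zeta(u-c_{e,i})+\big[c_{e,i}+\chi_r(v_{c_e}-c_{e,i})\big],
\]
and extend it by $v_{c_e}$ across the neck. Apply \eqref{eq:J1} to the first term, noting that $(\ep/\rho)^{k-1}W'\le C\alpha W$. Apply \eqref{eq:J2} to the bracket. By Proposition~\ref{prop:neck}(c), $\cJ_e$ maps the bracket to $(\sK_ec_e)_i\varphi_{e,i}+O(W\ep/r)$.
\end{proof}

\subsection{A right inverse}
Let $\cH(X,w)$ be the $L^2(\Sigma)$-gradient, with respect to $w$, of the volume of the normal graph $\exp w$ in the metric $\phi_X^*g$. Then $\cH(0,0)=-H_\Sigma$, and the linearization at the origin has the form $\cB X+\cJ w$, where $\|\cB X\|_W\lesssim\|X\|_{C^2}$. We define $\langle\cdot,\cdot\rangle$ and $F_\nu$ on $\Sigma$ as on $S$.

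\begin{lemm}\label{lemm:consistent}
If $\|X\|_*\le1$, then $\big|F_\nu(\cB X)-\ell^{-n}\int_M\cL X\cdot Y_\nu\big|\lesssim\alpha$.
\end{lemm}

\begin{proof}
By the first variation formula, $\int_\Sigma\cB X\cdot Y_\nu=\int_\Sigma\mathfrak b$. Here $\mathfrak b$ is a function on $G_k(M)$ of the form $h*\nabla Y_\nu+\nabla h*Y_\nu$, with $h$ the Lie derivative of $g$ along $X$. Moreover $\int\mathfrak b\,dV=\int_M\cL X\cdot Y_\nu$. The function $\mathfrak b$ and its derivative in the plane are $O(\ell^{-1})$, and its derivative in the point is $O(\ell^{-2})$.

We compare $\Sigma$ with $S$ on a ball of radius $C\ell$ of a sheet. Integration by parts gives $\fint|\nabla u^0|^2\lesssim E$. So the average tilt is $\lesssim r+A/\lambda+E^{1/2}\le3\lambda$, and the average displacement is $\lesssim r^2+A\le\lambda^2$. The cores occupy a fraction $O(\ep)$. Replacing $\Sigma$ by $S$ thus changes $F_\nu(\cB X)$ by $\lesssim\lambda/\ell$.

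Now integrate by parts on each sphere. This replaces $\mathfrak b$ by a function on $Z$ that is bilinear in the $2$-jet of $X$ and the value of $Y_\nu$. Lemma~\ref{lemm:spoil}(b) applies to that function.
\end{proof}

\begin{prop}\label{prop:inverse}
There is a linear map $h\mapsto(X,w,\kappa)$, with $\kappa$ a Killing field, such that
\[
\cB X+\cJ w+\kappa^\perp=h,\qquad\|X\|_*+\|w\|_*+\|\kappa\|\lesssim T^C\|h\|_W .
\]
\end{prop}

\begin{proof}
Let $\|h\|_W\le1$. By a Neumann series, it suffices to solve the equation up to an error of norm $o(1)$.

\emph{Step 1: the net forces.} Using bumps in the balls where one member of the partition of unity equals $1$, choose a vector field $\bar h$ with $\ell^{-n}\int\bar h\cdot Y_\nu=F_\nu(h)$ and $|\nabla^i\bar h|\lesssim\ell^{-i}$. The endomorphism $\mathsf av=\int_{Z_x}v^\perp d\mu_x$ is positive definite. By non-degeneracy we can solve $\cL X+\mathsf a\kappa=\bar h$, with $X$ orthogonal to the Killing fields. Elliptic estimates give $\|X\|_*+\|\kappa\|\lesssim1$. By Lemmas~\ref{lemm:consistent} and~\ref{lemm:spoil}(b), the field $h_1=h-\cB X-\kappa^\perp$ satisfies $\|h_1\|_W\lesssim1$ and $|F_\nu(h_1)|\lesssim\alpha$.

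\emph{Step 2: the necks.} Let $h_e$ be the part of $h_1$ in $\{|y|\le r_1\}$ in the zone of $e$. Solve $\cJ_ev_e=h_e$ on $\cN_e$, by Proposition~\ref{prop:neck}(b). On an end, the coefficients of $\cJ_e+\Delta$ of order $j$ are $O(\ep^{k-1}\rho^{j-k-1})$. Writing $v_e$ there as a Newtonian potential, we obtain
\[
|v_e|\lesssim\ep^{k-1}\rho^{2-k},\quad|\nabla v_e|\lesssim(\ep/\rho)^{k-1},\quad\|\nabla^2v_e\|_W\lesssim1 .
\]
For $|y|\approx r$ we also obtain $|v_e-q_{e,i}\Gamma|\lesssim\ep^{k-1}r_1r^{1-k}$, with the corresponding derivative estimates, where $|q_{e,i}|\lesssim\ep^{k-1}$. Green's formula with the translation fields gives $q_{e,0}+q_{e,1}=\int h_e$ in $\RR^n$.

By \eqref{eq:J2}, we have $h_1-\cJ\sum\chi_rv_e=h_2$ up to an error $\lesssim\alpha$, where
\[
h_2=h_1-\sum h_e+\sum q_{e,i}\varphi_{e,i}.
\]
This is a function on $S$ with $\|h_2\|_{W'}\lesssim1$. The total force in each zone has not changed, and $Y_\nu$ varies by $O(r/\ell)$ over a zone. So $|F_\nu(h_2)|\lesssim\alpha$.

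\emph{Step 3: oscillations below scale $\lambda$.} By Lemma~\ref{lemm:potential}, we may apply Lemma~\ref{lemm:lift} to $G(h_2-\sA h_2)$, with $c=0$. This removes $h_2-\sA h_2$ up to an error $\lesssim\alpha$. There remains $h_3=\sA h_2$, for which $|h_3|\lesssim1$ and $|F_\nu(h_3)|\lesssim\alpha$.

\emph{Step 4: the network.} Proposition~\ref{prop:model}, multiplied by $\ep=\ell^2$, gives $u$ with
\[
|u|\lesssim T^C\ep,\qquad|-\Delta u+\ell^{-2}\cK u-h_3|\lesssim1/T .
\]
Thus $u$ is the image under $G$ of a function of size $\lesssim T^C$. So $|\nabla u|\lesssim T^C\ell$ and $\|\nabla^2u\|_{W'}\lesssim T^C$. Apply Lemma~\ref{lemm:lift} with $c_{e,i}=\sA u(p_{e,i})$, and put $h_4=\sum(\sK_ec_e)_i\varphi_{e,i}$. By the definition of $\cK$, we have $|\sA h_4-\ell^{-2}\cK u|\lesssim T^C\alpha$. We remove $h_4-\sA h_4$ as in Step 3.

The total error is $\lesssim T^{-1}+T^C\alpha$, which tends to zero if $\delta_0$ is small.
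\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The nonlinear equation}
The operator $\cH$ is affine in $\nabla^2w$, in $\mathrm{II}$, in $\nabla\mathrm{II}*w$, and in the first derivatives of $\phi_X^*g$ at $\exp w$. Its coefficients are smooth functions of the point, of $w$, $\nabla w$ and $\mathrm{II}*w$, and of $\phi_X^*g$ at $\exp w$. Recall that $|\mathrm{II}|+\ep|\nabla\mathrm{II}|\lesssim W\le C/\ep$. Recall also that $\ep|\nabla^3X|\le\|X\|_*$, which controls the dependence on the point $\exp w$. It follows that
\[
\cH(X,w)-\cH(0,0)-\cB X-\cJ w
\]
has Lipschitz constant $\lesssim s$, as a map into $\|\cdot\|_W$, on the ball $\|X\|_*+\|w\|_*\le s\le\alpha$.

Lemma~\ref{lemm:approx}(a), Proposition~\ref{prop:inverse} and the contraction principle now give a solution of
\begin{equation}\label{eq:solution}
\cH(X,w)+\kappa^\perp=0,\qquad\|X\|_*+\|w\|_*+\|\kappa\|\lesssim T^CE/\ep .
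\end{equation}
The field $\phi_X^*\kappa$ is Killing for $\phi_X^*g$, so the first variation of the graph along it vanishes. Modulo tangential fields, it corresponds to the variation $\kappa^\perp+o(\|\kappa\|)$ of $w$. Therefore $\langle\kappa^\perp,\kappa^\perp\rangle=o(\|\kappa\|^2)$.

By Lemma~\ref{lemm:spoil}(b) and the construction of $\Sigma$, we have $\frac1{2N}|\Sigma|\to V$. As $V$ has positive density, $\langle\kappa^\perp,\kappa^\perp\rangle\ge c\|\kappa\|^2$, and so $\kappa=0$. Thus
\[
F_\ep=\phi_X\circ\exp w:\Sigma\to(M,g)
\]
is a minimal immersion of class $W^{2,p}$. It is smooth by elliptic regularity.

\subsection{Embeddedness and convergence}
Take $\delta_0$ so small that $T^C\le\alpha^{-1/2}$ in \eqref{eq:solution}. Then
\[
|w|\lesssim\alpha^{-1/2}E=\alpha^{1/4}\tau .
\]
Suppose two points have the same image under $\exp w$. They are within $\tau/2$ of each other in $M$, and hence within $C\tau$ in $\Sigma$, by Lemma~\ref{lemm:approx}(b). But $\exp w$ is injective on intrinsic balls of radius $C\tau$, since $\tau\sup|\mathrm{II}|$, $|\mathrm{II}||w|$ and $|\nabla w|$ all tend to zero. So $\exp w$ is injective. As $\phi_X$ is a diffeomorphism, $F_\ep$ is an embedding.

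Finally, \eqref{eq:solution} shows that $\frac1{2N}|F_\ep(\Sigma)|\to V$ as $\ep\to0$. By Proposition~\ref{prop:family}, the normalization of $V$ can be taken arbitrarily close to $V_0$. A diagonal argument completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
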